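\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\RR}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\BB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Stability of the Harnack inequality with drift]
{Stability of the parabolic Harnack inequality\\
for diffusions with arbitrary incompressible drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K10, 35B65, 35K08, 58J35, 60J60}

\begin{abstract}
We consider the operators $\partial_t+b\cdot\nabla-\dv(A\nabla)$ on a
weighted manifold, with $b$ divergence free and $A$ measurable. We
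prove that if a scale invariant Harnack inequality holds for one
uniformly elliptic $A$, then it holds for all of them, together with
two-sided bounds for the fundamental solution. No sector condition or
other quantitative bound on the drift is assumed, and nothing is
assumed about the Harnack inequality for the symmetric part.
\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

This paper is concerned with the parabolic operator
\begin{equation}\label{P}
P_A=\partial_t+b(t,x)\cdot\nabla-\dv\big(A(t,x)\nabla\big),
\qquad z=(t,x)\in\X=\RR\times M .
\end{equation}
Here $M$ is a connected Riemannian manifold without boundary, $\mu$ is
a measure on $M$ with a smooth positive density, and $\dv$ is the
divergence with respect to $\mu$. The vector field $b$ is measurable
and locally bounded, and $\dv b(t,\cdot)=0$. The field $A$ of
endomorphisms of $TM$ is measurable, not necessarily symmetric, and
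\emph{$\Lambda$-elliptic} for some $\Lambda\geq1$:
\[
A\xi\cdot\xi\geq\Lambda^{-1}|\xi|^2,\qquad |A\xi|\leq\Lambda|\xi| .
\]
Any smooth autonomous nondegenerate diffusion operator takes this form
when the density of $\mu$ is a positive solution of the stationary
adjoint equation. We integrate on $\X$ with respect to $dz=dt\,d\mu$,
and write $|E|$ for the measure of $E\subset\X$.

When $b=0$, the parabolic Harnack inequality is known to be
\emph{stable}: if it holds for one uniformly elliptic $A$, it holds
for the others. On $\RR^n$ this is the theorem of Moser \cite{Mo}. On
manifolds it is due to Grigor'yan \cite{Gr} and Saloff-Coste
\cite{SC}, and on Dirichlet spaces to Sturm \cite{St}. For a space-time
scaling other than $t\sim r^2$, stability was proved by Barlow and Bass
\cite{BB} on graphs, and by Barlow, Bass and Kumagai \cite{BBK} on
metric measure spaces. Barlow and Murugan \cite{BM} then obtained it
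for the elliptic Harnack inequality. These results rest on a
characterization of the Harnack inequality by functional inequalities
for the symmetric energy form.

In the presence of a drift, the known results start from a symmetric
operator which already satisfies the Harnack inequality, and control
the drift by its energy. On $\RR^n$, Osada \cite{Os} allowed $b$ to be
the divergence of a bounded skew matrix, and this was extended to BMO
matrices in \cite{SSSZ,QX}. The most general results that we know are
those of Lierl and Saloff-Coste \cite{LS} and Lierl \cite{Li}, in which
the skew part obeys inequalities of sector type.

A drift can, however, change the geometry of the Harnack inequality.
The standard example is the kinetic operator
$\partial_t+v\cdot\nabla_x-\Delta_v$, whose symmetric part does not act
in $x$. Its rough perturbations satisfy the Harnack inequality
\cite{PP,GIMV,GI}. Dietert and Hirsch \cite{DH} proved weak Harnack
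inequalities for more general rough hypoelliptic equations, assuming
estimates for a smooth comparison problem. These proofs localize with
smooth cutoff functions, and use the size of their derivative along the
drift. To our knowledge it has remained open whether the Harnack
inequality is stable for \eqref{P} in general, when the only
information on $b$ is that the inequality holds for one $A$. We show
that it is.

The Harnack cylinders may have to move with the flow, so we describe
them by a continuous quasi-distance $D$ on $\X$, measured in units of
time. Thus $D$ is symmetric, vanishes exactly on the diagonal, and
satisfies $D(z,z'')\leq C_D(D(z,z')+D(z',z''))$. Let $t(z)$ be the time
coordinate of $z$, and $\BB(z,T)=\{D(z,\cdot)\leq T\}$. We assume:
\begin{itemize}
\item[(D1)] the balls $\BB(z,T)$, $T>0$, are compact and form a basis
of neighbourhoods of $z$;
\item[(D2)] $|t(z)-t(z')|\leq D(z,z')$, and for all $z\in\X$ and
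$\tau\in\RR$ there is $z'$ with $t(z')=t(z)+\tau$ and
$D(z,z')\leq C_D|\tau|$;
\item[(D3)] $|\BB(z,2T)|\leq C_D|\BB(z,T)|$.
\end{itemize}
A \emph{solution} is a local weak solution, and ``near $\Omega$'' means
in a neighbourhood of $\Omega$. Solutions are continuous by the
classical local theory.

We say that $P_A$ satisfies the \emph{Harnack inequality} (H) if for
every $k\geq1$ there are $K,C\geq k$ with the following property. If
$T=t(z')-t(z)>0$ and $D(z,z')\leq kT$, then
\begin{equation}\label{H}
u(z)\leq C\,u(z')
\end{equation}
for every $u$ which solves $P_Au=0$ near, and is nonnegative on, the set
\[
\Omega=\{\zeta\in\BB(z,KT):\ t(z)-T/k\leq t(\zeta)\leq t(z')\}.
\]

Let $\Gamma(z,z')$ be the minimal fundamental solution of $P_A$. We say
that $P_A$ satisfies (HK) if there are positive constants $C$, $c$,
$\gamma$ and $c_k$, $k\geq1$, such that for $z=(t,x)$, $z'=(s,y)$ and
$T=t-s>0$,
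\begin{gather}
\int_M\Gamma(z,z')\,d\mu(y)=1,\qquad
\int_M\Gamma(z,z')\,d\mu(x)=1,\label{cons}\\
\Gamma(z,z')\leq\frac{C\,T}{|\BB(z,T)|}
\exp\big(-c\,(D(z,z')/T)^\gamma\big),\label{upper}\\
\Gamma(z,z')\geq\frac{c_k\,T}{|\BB(z,T)|}
\qquad\text{if }D(z,z')\leq kT.\label{lower}
\end{gather}
For the adjoint $P_A^*$, both conditions are understood after reversing
time. Here is our main theorem.

\begin{thm}\label{th1}
Let $D$ satisfy {\rm(D1)--(D3)}. Suppose that $P_{A_0}$ satisfies
{\rm(H)} or {\rm(HK)} for one $\Lambda$-elliptic field $A_0$. Then, for
every $\Lambda$-elliptic field $A$, both $P_A$ and $P_A^*$ satisfy
{\rm(H)} and {\rm(HK)}. The constants depend only on $\Lambda$, $C_D$
and the constants in the condition assumed for $P_{A_0}$.
\end{thm}

In contrast with \cite{Os,SSSZ,QX,LS,Li}, no norm of $b$ enters the
constants, and the operator obtained by deleting $b$ need not satisfy
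(H); see Remark \ref{couette}. The local boundedness of $b$ serves only
to make the classical qualitative theory available.

Next we turn to the usual form of the Harnack inequality. Let $d$ be a
geodesic distance on $M$ which induces its topology and has compact
closed balls. Let $\Psi$ be an increasing homeomorphism of $[0,\infty)$
such that, for some $1<\beta_1\leq\beta_2$,
\[
C_\Psi^{-1}(R/r)^{\beta_1}\leq\Psi(R)/\Psi(r)\leq C_\Psi(R/r)^{\beta_2},
\qquad 0<r\leq R .
\]
The inequality PHI$(\Psi)$ states that, for all $s,x,r$, with
$T=\Psi(r)$, every nonnegative solution in $(s,s+4T)\times B_d(x,2r)$
satisfies
\[
\sup_{(s+T,s+2T)\times B_d(x,r)}u\leq
C_H\inf_{(s+3T,s+4T)\times B_d(x,r)}u .
\]
In the second theorem, volume doubling is not among the hypotheses.

\begin{thm}\label{th2}
If $P_{A_0}$ satisfies {\rm PHI}$(\Psi)$ for one $\Lambda$-elliptic
field $A_0$, then $P_A$ and $P_A^*$ satisfy {\rm PHI}$(\Psi)$ for every
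$\Lambda$-elliptic field $A$. The constant depends only on $\Lambda$,
$C_H$, $C_\Psi$, $\beta_1$ and $\beta_2$.
\end{thm}

\begin{rmk}
The measure $\mu$ and the drift $b$ are kept fixed in both theorems. We
do not treat changes of $\mu$, the elliptic Harnack inequality, or
operators which degenerate locally.
\end{rmk}

\begin{rmk}
Several ingredients of the proof are known. Cutoff functions are built
from resolvents in the symmetric theory \cite{BB,AB}. Gaining
integrability and positivity by comparison with a model operator is the
method of \cite{PP,GIMV,GI,DH}. We also use the iteration of De Giorgi
\cite{DG}, and pass from a growth lemma to the Harnack inequality as in
\cite{KS}. The main new point is Lemma \ref{key}. Our cutoff is a small
negative power of a function which solves an equation for $P_{A_0}$
\emph{with the same drift}. The drift then cancels exactly, and the
convexity of the power absorbs the error due to $A\neq A_0$. Convex
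functions of two solutions with different matrices are used, for
another purpose, in \cite{CD}.
\end{rmk}

The plan is the following. Section \ref{sect2} shows that (H) implies
(HK). In Section \ref{sect3} we construct the cutoff functions and
prove an energy estimate which does not involve $b$. Theorem \ref{th1}
is proved in Section \ref{sect4}. Section \ref{sect5} contains the proof
of Theorem \ref{th2} and applications, including nonlinear equations.

\section{Estimates for the fundamental solution}\label{sect2}

We write $P_0=P_{A_0}$ and $X_0=\partial_t+b\cdot\nabla$. From now on
$\Gamma$ is the minimal fundamental solution of $P_0$. The letters
$c,C,\gamma$ denote positive constants with the dependence stated in
Theorem \ref{th1}; they may change from line to line.

By a theorem of Mac\'{\i}as and Segovia \cite{MS}, there are
$\beta\geq1$ and a distance $\varrho$ on $\X$ with
$D\leq\varrho^\beta\leq CD$, where $\beta$ and $C$ depend only on $C_D$.
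Replacing $D$ by $\varrho^\beta$ only changes the constants in our
conditions, so we assume $D=\varrho^\beta$. Set
\begin{gather*}
B(z,r)=\{\varrho(z,\cdot)\leq r\},\qquad
B^-(z,r)=B(z,r)\cap\{t\leq t(z)\},\\
V(z,r)=|B(z,r)|,\qquad Z_\sigma=\{\varrho(\cdot,Z)\leq\sigma\}.
\end{gather*}
Then $|t(z)-t(z')|\leq\varrho(z,z')^\beta$, and for some $\nu>0$,
\begin{equation}\label{doubling}
V(z,R)\leq C(R/r)^\nu V(z,r),\qquad 0<r\leq R .
\end{equation}
The hypotheses are invariant if we divide $\varrho$ by $r$, divide $t$
and the metric tensor by $r^\beta$, multiply $b$ by $r^\beta$, and
multiply $\mu$ by a constant. To \emph{normalize at $(z,r)$} means to
arrange in this way that $r=1$ and $V(z,1)=1$.

We recall some classical facts \cite{Ar,LSU}. The function $\Gamma$ is
the increasing limit of the Dirichlet Green functions of an exhaustion
of $M$. It vanishes for $t(z)\leq t(z')$, and $\Gamma(\cdot,z')$ is a
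solution in $\X\setminus\{z'\}$. Since $\dv b=0$, both integrals in
\eqref{cons} are at most $1$, and they do not increase as the variable
time moves away from the fixed one. For $\kappa>0$ let $\G_\kappa$ be the
operator with kernel
\[
\Gamma_\kappa(z,z')=e^{-\kappa(t(z)-t(z'))}\Gamma(z,z').
\]
If $f$ is bounded, $v=\G_\kappa f$ is a bounded continuous solution of
$(P_0+\kappa)v=f$. If moreover $f\geq0$ has compact support, then
\begin{equation}\label{energy}
\int_{\{v\leq l\}}|\nabla v|^2\leq\Lambda\int f\,\min(v,l),
\qquad 0<l\leq\infty .
\end{equation}
This follows by testing the approximating Dirichlet problems with the
truncation of the solution at height $l$; the drift contributes
nothing. The same facts hold for $P_0^*$ and $\G_\kappa^*$.

We shall also need the chain rule. Let $u=(u_1,\dots,u_p)$ be locally
bounded, with $\nabla u_i\in L^2_{loc}$ and $X_0u_i=\dv F_i+f_i$, where
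$F_i\in L^2_{loc}$ and $f_i\in L^1_{loc}$. If $H$ has locally Lipschitz
partial derivatives $H_i$, then in the sense of distributions
\begin{equation}\label{chain}
X_0H(u)=\sum_i\Big(\dv\big(H_i(u)F_i\big)-F_i\cdot\nabla\big(H_i(u)\big)
+H_i(u)f_i\Big).
\end{equation}
To see this, mollify $u$ in $t$. The functions $H_i(u^\eps)$ are
locally bounded and converge almost everywhere along a subsequence, and
their gradients converge weakly in $L^2_{loc}$, so one can pass to the
limit. In particular, for functions of this class,
\begin{equation}\label{product}
P_0(\chi u)=\chi P_0u+uP_0\chi-(A_0+A_0^T)\nabla\chi\cdot\nabla u .
\end{equation}
Finally, let $\varphi$ be bounded with compact support in
$\{t\leq t_*\}$, and $\psi=\G_1^*\varphi$, so that $\psi=0$ for
$t\geq t_*$. Let $W$ be in the above class near $\{t\leq t_*\}$, with
support meeting this set in a compact set, and write
$(P_0+1)W=\dv F+f$. Integrating \eqref{chain} for $W\psi$ gives
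\begin{equation}\label{dual}
\int W\varphi=\int\big(f\psi-F\cdot\nabla\psi\big).
\end{equation}

The bound \eqref{upper} is equivalent, with other constants, to
\begin{equation}\label{res}
\Gamma_\kappa(z,z')\leq\frac{Cr^\beta}{V(z,r)}
\exp\big(-c(\kappa r^\beta)^\gamma\big),
\qquad r=\varrho(z,z'),\quad\kappa>0 .
\end{equation}
Indeed, $T=t(z)-t(z')\leq r^\beta$, and by \eqref{doubling} the
prefactors in \eqref{upper} and \eqref{res} agree up to a power of
$r^\beta/T$. For one implication take $\kappa=1/T$. For the other use
$\max(\kappa T,r^\beta/T)\geq(\kappa r^\beta)^{1/2}$. Summing
\eqref{res} over dyadic shells, we get
\begin{equation}\label{tail}
\kappa\int_{\X\setminus B(z,r)}
\big(\Gamma_\kappa(z,\zeta)+\Gamma_\kappa(\zeta,z)\big)\,d\zeta
\leq C\exp\big(-c(\kappa r^\beta)^\gamma\big),\qquad\kappa r^\beta\geq1 .
\end{equation}

The goal of this section is the following result. Its counterpart for
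symmetric operators is well known, see \cite{HS}.

\begin{prp}\label{prp1}
If $P_0$ satisfies {\rm(H)}, then it satisfies {\rm(HK)}.
\end{prp}

Its proof relies on two lemmas.

\begin{lem}\label{lemup}
If $P_0$ satisfies {\rm(H)}, then \eqref{res} and the first identity in
\eqref{cons} hold.
\end{lem}

\begin{proof}
Let $r=\varrho(z,z')>0$, let $\eps>0$ be small, and put
$\tau=(\eps r)^\beta$. By (D2) there is $z_1\in B(z,C\eps r)$ with
$t(z_1)=t(z)+2\tau$. Every $\zeta\in B(z_1,\eps r)$ satisfies
$\tau\leq t(\zeta)-t(z)\leq3\tau$. So (H) applies to the pair $z,\zeta$
with $k$ independent of $\eps$, and the corresponding set $\Omega$ lies
in $B(z,C\eps r)$. Fix $\eps$ so that this ball avoids $z'$. Then
$\Gamma(z,z')\leq C\Gamma(\zeta,z')$. Integrating in $\zeta$ and using
\eqref{doubling}, we obtain
\begin{equation}\label{rough}
\Gamma(z,z')\leq Cr^\beta/V(z,r).
\end{equation}

Next we claim that if $h\geq0$ solves $(P_0+\kappa)h=0$ near
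$B^-(z,r)$, then
\begin{equation}\label{decay}
h(z)\leq C\exp(-c\,r\kappa^{1/\beta})\sup_{B^-(z,r)}h .
\end{equation}
Choose $z_1$ by (D2) with $t(z_1)=t(z)-1/\kappa$. The set $\Omega$ of
the pair $z_1,z$ lies in $B^-(z,r_0)$, where $r_0=C\kappa^{-1/\beta}$.
If $r\geq r_0$, let $S$ be the supremum of $h$ on $B^-(z,r_0)$. The
function $S-e^{\kappa(t-t(z))}h$ is a solution for $P_0$, is
nonnegative on $\Omega$, and is at least $(1-e^{-1})S$ at $z_1$. Hence
$h(z)\leq(1-c)S$ by (H). Iterating this $[r/r_0]$ times proves
\eqref{decay}.

Apply \eqref{decay} to $\Gamma_\kappa(\cdot,z')$ on
$B^-(z,\varrho(z,z')/2)$, and bound the supremum by \eqref{rough} and
\eqref{doubling}. This gives \eqref{res}. Applying \eqref{decay} to
$1-\G_11$ with $r\to\infty$ gives $\G_11=1$. By monotonicity in time,
the first identity in \eqref{cons} follows.
\end{proof}

\begin{lem}\label{barrier}
Assume \eqref{res} and the first identity in \eqref{cons}. There is
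$m>0$ with the following property. Let $Z$ be compact, $0<\sigma\leq1$
and $0<\eps\leq1/4$. Then there are a number $\kappa$ with
$1\leq\kappa\leq C(\sigma^{-1}\log(1/\eps))^m$ and a continuous function
$h:\X\to[0,1]$ such that
\begin{equation}\label{hprop}
\begin{gathered}
h\leq\eps\ \text{ on }Z,\qquad h\geq3/4\ \text{ outside }Z_\sigma,\\
-\kappa h\leq P_0h\leq\kappa,\qquad
\int|\nabla h|^2\leq\Lambda\kappa|Z_\sigma| .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Take
\[
h=1-\kappa\G_\kappa\one_{Z_{\sigma/2}}
=\kappa\G_\kappa\one_{\X\setminus Z_{\sigma/2}},\qquad
\kappa=C\sigma^{-\beta}(\log(1/\eps))^{1/\gamma},
\]
with $C$ large. The first two properties follow from \eqref{tail}. The
third holds because $(P_0+\kappa)h=\kappa\one_{\X\setminus Z_{\sigma/2}}$.
The last is \eqref{energy} for $1-h$.
\end{proof}

We note a special case. Suppose $V(z_0,1)=1$ and $R\geq1$. Take
$Z=B(z_0,R)$, $\sigma=1$ and $\eps=1/4$. Compose $h$ with a fixed smooth
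function with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ on
$[1/2,1]$. By \eqref{chain}, the resulting function $\chi_R$ satisfies
\begin{equation}\label{chi}
\chi_R=1\ \text{on }B(z_0,R),\quad
\chi_R=0\ \text{outside }B(z_0,R+1),\quad
\int\big(|\nabla\chi_R|^2+|P_0\chi_R|\big)\leq CR^\nu ,
\end{equation}
and $\nabla\chi_R$ and $P_0\chi_R$ vanish on $B(z_0,R)$.

\smallskip
\emph{Proof of Proposition \ref{prp1}.} After Lemma \ref{lemup}, it
remains to prove the second identity in \eqref{cons} and the bound
\eqref{lower}.

Fix $z_0$ and normalize at $(z_0,1)$. Let $\varphi\geq0$ be bounded with
compact support, and $v=\G_1\varphi$. By \eqref{res}, for large $R$ we
have $v\leq\eps_R$ outside $B(z_0,R)$, where $\eps_R>0$ decays faster
than any power of $R$. Integrate \eqref{product} for $\chi_Rv$ over
$\X$, and use \eqref{chi} and \eqref{energy} with $l=\eps_R$. This gives
\[
\Big|\int\chi_Rv-\int\varphi\Big|
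\leq C\eps_RR^\nu+CR^{\nu/2}\Big(\eps_R\int\varphi\Big)^{1/2}.
\]
Letting $R\to\infty$, we find $\int\G_1\varphi=\int\varphi$. So
$\G_1^*1=1$, which gives the second identity in \eqref{cons}.

For \eqref{lower}, normalize at $(z',T^{1/\beta})$ and assume $t(z')=0$,
so that $t(z)=1$. The integral of $\Gamma(\cdot,z')$ over
$[1/4,1/2]\times M$ equals $1/4$. By \eqref{tail}, there is a constant
$R$ such that at least half of it comes from $B(z',R)$. Hence
$\Gamma(\zeta,z')\geq c$ at some $\zeta\in B(z',R)$ with
$1/4\leq t(\zeta)\leq1/2$. Apply (H) to the pair $\zeta,z$, with a
parameter which is at least $4$ and large in terms of $k$ and $R$. The
set $\Omega$ then lies in $\{t>0\}$, and we get $\Gamma(z,z')\geq c_k$.
By \eqref{doubling}, this is \eqref{lower}. \qed

\section{Cutoff functions and energy estimates}\label{sect3}

In this section and the next, $P_0$ satisfies (HK) and $A$ is any
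$\Lambda$-elliptic field.

The usual energy estimate needs a cutoff function $\chi$ with bounds on
$|\nabla\chi|^2$ and $X_0\chi$, and we have no such bounds. For the
function $h$ of Lemma \ref{barrier}, the equation gives $X_0h$ in terms
of $\dv(A_0\nabla h)$, but the density $|\nabla h|^2$ may concentrate on
small sets. We shall therefore compose $h$ with a function so convex
that this density appears with a favourable sign, apart from an
arbitrarily small remainder. The price is only a power of a logarithm.

\begin{lem}\label{key}
Let $Z$ be compact, $0<\sigma\leq1$, $0<\delta\leq1/64$ and
$t_*\in\RR$. Suppose that $u$ solves $P_Au=0$ near
$Z_\sigma\cap\{t\leq t_*\}$ and is nonnegative on this set. Put
$w=(1-u)_+$ and
\[
a=\big(\sigma^{-1}\log(1/\delta)\big)^m
\Big(\int_{Z_\sigma\cap\{t<t_*\}}w^2+\delta|Z_\sigma|\Big).
\]
Then
\begin{equation}\label{cacc}
\int_{Z\cap\{t<t_*\}}|\nabla w|^2\leq Ca .
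\end{equation}
Moreover, there is a function $W\geq0$, supported in $Z_\sigma$, with
$W\geq w^2/16$ on $Z$ and
\begin{equation}\label{sub}
(P_0+1)W\leq\dv F+f\quad\text{in }\{t<t_*\},\qquad
\int_{\{t<t_*\}}\big(|F|^2+f\big)\leq Ca ,
\end{equation}
where $F$ and $f\geq0$ are supported in $Z_\sigma$. The difference of
the two sides in \eqref{sub} is an integrable function.
\end{lem}

\begin{proof}
Let $\theta=1/(16\Lambda^4)$ and define $\eps$ by $\eps^{2\theta}=\delta$.
Take $\kappa$ and $h$ from Lemma \ref{barrier}, so that
$\kappa\leq C(\sigma^{-1}\log(1/\delta))^m$. Set
\[
\Phi(h)=\eps^\theta\big((h+\eps)^{-\theta}-2^\theta\big)_+,\qquad
W=w^2\,\Phi(h)^2 .
\]
Then $0\leq\Phi\leq1$, and $\Phi(h)=0$ outside $Z_\sigma$. On $Z$ we have
$\Phi(h)\geq2^{-\theta}-2^\theta\delta^{1/2}\geq1/4$.

As a function of $(u,h)$, $W$ has the locally Lipschitz derivatives
$W_u=-2w\Phi^2$ and $W_h=2w^2\Phi\Phi'$. We apply \eqref{chain} with
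\[
X_0u=\dv(A\nabla u),\qquad X_0h=\dv(A_0\nabla h)+P_0h ,
\]
and subtract $\dv(A_0\nabla W)$. The result is $P_0W=\dv F+J$, where
\[
F=2w\Phi^2(A-A_0)\nabla w,\qquad
J=-A\nabla u\cdot\nabla W_u-A_0\nabla h\cdot\nabla W_h+W_hP_0h .
\]
The drift does not occur in $F$ or $J$. Almost everywhere on
$\{\Phi=0\}$ we have $J=0$, and on $\{\Phi>0\}$,
\begin{align*}
J={}&-2\Phi^2A\nabla w\cdot\nabla w
-4w\Phi\Phi'\big(A\nabla w\cdot\nabla h+A_0\nabla h\cdot\nabla w\big)\\
&-2w^2(\Phi'^2+\Phi\Phi'')A_0\nabla h\cdot\nabla h+2w^2\Phi\Phi'P_0h .
\end{align*}
The second term is at most
\[
8\Lambda w\Phi|\Phi'||\nabla w||\nabla h|
\leq\Lambda^{-1}\Phi^2|\nabla w|^2+16\Lambda^3w^2\Phi'^2|\nabla h|^2 .
\]
The last term is at most $2\kappa w^2$, because $\Phi'\leq0$,
$P_0h\geq-\kappa h$ and $h|\Phi'|\leq\theta$. Therefore, on $\{\Phi>0\}$,
\begin{equation}\label{J}
J\leq-\Lambda^{-1}\Phi^2|\nabla w|^2
+w^2\big(16\Lambda^3\Phi'^2-2\Lambda^{-1}\Phi\Phi''\big)|\nabla h|^2
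+2\kappa w^2 .
\end{equation}
Put $q=(2(h+\eps))^\theta$, which is less than $1$ on this set. Then
\[
\Phi'^2=\theta^2\delta\,(h+\eps)^{-2\theta-2},\qquad
\Phi\Phi''=\frac{1+\theta}{\theta}\,(1-q)\,\Phi'^2 .
\]
Where $q\leq1/2$, the bracket in \eqref{J} is nonpositive by the choice
of $\theta$. Where $q>1/2$, we have $h+\eps>2^{-1-1/\theta}$, and the
bracket is at most $C\delta$. Since $w\leq1$, we conclude that
\[
J+W\leq-\Lambda^{-1}\Phi^2|\nabla w|^2+f,\qquad
f=\big(C\delta|\nabla h|^2+3\kappa w^2\big)\one_{Z_\sigma}.
\]
By \eqref{hprop}, $\int_{\{t<t_*\}}f\leq Ca$.

Finally, test $P_0W=\dv F+J$ with nonincreasing functions of $t$ which
approximate $\one_{\{t<t_*\}}$. As $\dv b=0$ and $W\geq0$, we get
$\int_{\{t<t_*\}}J\geq0$. Hence
$\int_{\{t<t_*\}}\Phi^2|\nabla w|^2\leq Ca$. This proves \eqref{cacc},
and also \eqref{sub}, since $|F|\leq4\Lambda\Phi|\nabla w|$.
\end{proof}

The next lemma takes the place of the Sobolev inequality.

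\begin{lem}\label{gain}
Let $\alpha=\beta/(\beta+\nu)$. Suppose that $V(z,1)=1$ and
$Y\subset B(z,1)$, and let $\psi=\G_1^*\one_Y$. Then
\[
\psi\leq C|Y|^\alpha\ \text{ on }B(z,1),\qquad
\int|\nabla\psi|^2\leq C|Y|^{1+\alpha}.
\]
\end{lem}

\begin{proof}
Let $\zeta\in B(z,1)$ and $0<r\leq1$. By \eqref{cons}, the integral of
$\Gamma_1(\cdot,\zeta)$ over $B(\zeta,r)$ is at most $r^\beta$. On
$Y\setminus B(\zeta,r)$ this function is at most $Cr^{-\nu}$, by
\eqref{res} and \eqref{doubling}. Thus
$\psi(\zeta)\leq r^\beta+C|Y|r^{-\nu}$, and we take
$r=|Y|^{1/(\beta+\nu)}$. The second bound follows from the first and
\eqref{energy}.
\end{proof}

\section{Harnack inequality for rough operators}\label{sect4}

We shall deduce (H) for $P_A$ from the following growth property.

\begin{prp}\label{prp2}
For every $k\geq1$ there are $K,c_0>0$ with the following property. Let
$t(z)-t(z')\geq3r^\beta$ and $\varrho(z,z')\leq kr$. Let $u$ solve
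$P_Au=0$ near, and be nonnegative on, the set
\[
B(z',Kr)\cap\{t(z')-3r^\beta\leq t\leq t(z)\}.
\]
If $|\{u\geq1\}\cap B(z',r)|\geq V(z',r)/2$, then $u(z)\geq c_0$.
\end{prp}

We first treat the case in which $u\geq1$ on almost all of a ball.

\begin{lem}\label{DG}
There is $\delta_0>0$ with the following property. Let $u$ solve
$P_Au=0$ near $B^-(z,r)$ and be nonnegative on it. If
$|\{u<1\}\cap B^-(z,r)|\leq\delta_0V(z,r)$, then $u(z)\geq1/2$.
\end{lem}

\begin{proof}
Normalize at $(z,r)$. Put
\[
l_j=\tfrac12+2^{-j-1},\qquad Y_j=\{u<l_j\}\cap B^-(z,l_j),\qquad
\delta_j=\delta_0L^{-j},
\]
where $L>1$ will be chosen below. We prove by induction that
$|Y_j|\leq\delta_j$. The case $j=0$ is the hypothesis.

Apply Lemma \ref{key} to $u/l_j$, with $Z=B(z,l_{j+1})$,
$\sigma=2^{-j-2}$, $\delta=\delta_j$ and $t_*=t(z)$. Since
$Z_\sigma\subset B(z,l_j)$, the induction hypothesis gives
\[
a\leq C\big(2^j\log(1/\delta_j)\big)^m\delta_j .
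\]
On $Y_{j+1}$ we have $W\geq c\,4^{-j}$. Use \eqref{dual} with
$\varphi=\one_{Y_{j+1}}$, together with \eqref{sub} and Lemma
\ref{gain}. We obtain
\[
4^{-j}|Y_{j+1}|\leq
Ca^{1/2}|Y_{j+1}|^{(1+\alpha)/2}+Ca\,|Y_{j+1}|^\alpha ,
\]
and hence $|Y_{j+1}|^{1-\alpha}\leq C\,16^ja$. As
$1/(1-\alpha)>1+\alpha$, the logarithm can be absorbed:
\[
|Y_{j+1}|\leq C_1^{j+1}\delta_j^{1+\alpha},
\]
with $C_1>1$ independent of $L$ and $\delta_0$. Take $L=C_1^{1/\alpha}$,
and $\delta_0\leq1/64$ so small that $C_1\delta_0^\alpha\leq1/L$. Then
$|Y_{j+1}|\leq\delta_{j+1}$.

It follows that $u\geq1/2$ almost everywhere in $B^-(z,1/2)$, and so
$u(z)\geq1/2$ by continuity.
\end{proof}

\emph{Proof of Proposition \ref{prp2}.} Normalize at $(z',r)$ and assume
$t(z')=0$. In this proof the constants may depend on $k$. Let
$R\geq2k+4$ and the integer $N\geq1$ be large, to be chosen in this
order, and put $K=R+2$. Let $E=\{u\geq1\}\cap B(z',1)$, so that
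$|E|\geq1/2$.

\smallskip
\textbf{Step 1.} We replace $u$ by a supersolution with small gradient.
Define
\[
U=\Theta(u)=1-\frac1N\sum_{j=0}^{N-1}(1-2^ju)_+^2 .
\]
Then $0\leq U\leq1$, $U=1$ on $E$, and $U\leq2^{N+1}u$. Since $\Theta$ is
concave, \eqref{chain} shows that $P_AU$ is a nonnegative locally
integrable function. Thus
\begin{equation}\label{super}
P_0U\geq\dv\big((A-A_0)\nabla U\big).
\end{equation}
At a given point, the indices $j$ with $2^ju<1$ form an initial segment.
Summing a geometric series, we get
\[
|\nabla U|^2\leq\frac{16}{N^2}\sum_{j=0}^{N-1}|\nabla(1-2^ju)_+|^2 .
\]
Let $Z=B(z',R+1)\cap\{t\geq-2\}$. Then
$Z_1\subset B(z',K)\cap\{t\geq-3\}$, so we may apply \eqref{cacc} to
each $2^ju$ with $\sigma=1$, $\delta=1/64$ and $t_*=t(z)$. This gives
\begin{equation}\label{small}
\int_{Z\cap\{t<t(z)\}}|\nabla U|^2\leq\frac{C_R}{N}.
\end{equation}

\smallskip
\textbf{Step 2.} We estimate the measure of the set
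\[
Y=\{u<\eta\}\cap B^-(z,1),
\]
where $\eta>0$ is chosen below. Let $\psi=\G_1^*\one_Y$. Then
$0\leq\psi\leq1$, and $\int|\nabla\psi|^2\leq C$ by \eqref{energy}. The
time coordinate is at least $2$ on $Y$ and at most $1$ on $B(z',1)$. So
\eqref{lower} and \eqref{res} give
\begin{equation}\label{psi}
\psi\geq c_1|Y|\ \text{ on }B(z',1),\qquad
\psi\leq Ce^{-cR^\gamma}|Y|\ \text{ outside }B(z',R),
\end{equation}
with constants independent of $R$ and $N$.

Let $\chi=\chi_R$ be as in \eqref{chi}, with centre $z'$. Let
$\vartheta(t)$ be smooth and nondecreasing, equal to $0$ for $t\leq-2$
and to $1$ for $t\geq-1$. The function $W=\vartheta\chi U$ is supported
in $Z$ and satisfies $W\geq\one_E$. By \eqref{product}, \eqref{super} and
$\vartheta'\geq0$,
\[
(P_0+1)W\geq\one_E+\vartheta\chi\dv\big((A-A_0)\nabla U\big)
+\vartheta UP_0\chi-\vartheta(A_0+A_0^T)\nabla\chi\cdot\nabla U .
\]
We pair this with $\psi$ by means of \eqref{dual}. Recall that
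$P_0\chi=0$ on $B(z',R)$. Using \eqref{chi}, \eqref{small} and
\eqref{psi}, we get
\[
\int_YW\geq\Big(\frac{c_1}{2}-CR^\nu e^{-cR^\gamma}\Big)|Y|-C_RN^{-1/2}.
\]
Fix $R$ so that the bracket is at least $3c_1/8$. Take
$\eta=2^{-N-4}c_1$, so that $W\leq c_1/8$ on $Y$. Then
$|Y|\leq CN^{-1/2}$.

Now fix $N$ so that $|Y|\leq\delta_0V(z,1)$, which is possible by
\eqref{doubling}. Lemma \ref{DG}, applied to $u/\eta$, gives
$u(z)\geq\eta/2$. \qed

\medskip
\emph{Proof of Theorem \ref{th1}.} By Proposition \ref{prp1}, we may
assume that $P_0$ satisfies (HK). We first prove (H) for $P_A$, in three
steps.

\smallskip
\textbf{Step 1.} There is a constant $K_1$ such that every solution near
$B^-(\zeta,K_1r)$ satisfies
\begin{equation}\label{osc}
\osc_{B^-(\zeta,r)}u\leq(1-c)\osc_{B^-(\zeta,K_1r)}u .
\end{equation}
Indeed, choose $\zeta'\in B(\zeta,Cr)$ with
$t(\zeta')=t(\zeta)-4r^\beta$. Proposition \ref{prp2} applies to $\zeta'$
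and any point of $B^-(\zeta,r)$, and the sets that it involves lie in
$B^-(\zeta,K_1r)$ for a suitable $K_1$. Let $I$ and $S$ be the infimum
and supremum of $u$ on the latter set. If $S>I$, one of the functions
$2(u-I)/(S-I)$ and $2(S-u)/(S-I)$ is at least $1$ on half of
$B(\zeta',r)$. This gives \eqref{osc}.

\smallskip
\textbf{Step 2.} Let $k$, $z$, $z'$ and $u$ be as in (H), with $K$ still
to be fixed. By scaling we may assume $t(z)=0$ and $t(z')=1$. We claim
that there are $n>0$ and $\eps=\eps(k)>0$ such that
\begin{equation}\label{poly}
u(z')\geq c_k\,r^n\inf_{B^-(\zeta,r)}u,\qquad
\zeta\in B(z,\eps/2),\quad 0<r\leq\eps/2 .
\end{equation}
Suppose that $u\geq1$ on a ball $B(\zeta,r)$. Choose
$\zeta_1\in B(\zeta,Cr)$ with $t(\zeta_1)=t(\zeta)+(3+2^\beta)r^\beta$.
By Proposition \ref{prp2}, $u\geq2^{-n}$ on $B(\zeta_1,2r)$, for a
constant $n$. After $j$ repetitions, $u\geq2^{-nj}$ on a ball
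$B(\zeta_j,2^jr)$. This ball, and all the sets used so far, lie in
$B(\zeta,C_22^jr)$ for a constant $C_2$.

Fix $\eps$ with $((C_2+1)\eps)^\beta\leq1/(4k)$. For $\zeta\in B(z,\eps)$
and $r\leq\eps$, stop when $\eps/2<2^jr\leq\eps$. All the sets used then
lie in $B(z,(C_2+1)\eps)$, which is contained in $\Omega$, and
$|t(\zeta_j)|\leq1/(4k)$. Apply Proposition \ref{prp2} once more, to
$\zeta_j$ and $z'$ with radius $\eps/2$. The times involved lie in
$[-1/k,1]$, so the set used lies in $\Omega$ if $K$ is large in terms of
$k$. This fixes $K$ and gives $u(z')\geq c_kr^n$. By (D2), each set
$B^-(\zeta,r)$ contains a ball of radius $cr$, and \eqref{poly} follows.

\smallskip
\textbf{Step 3.} By \eqref{osc}, there is $\lambda\in(0,1)$ such that the
oscillation of $u$ on $B^-(\zeta,\lambda r)$ is at most $2^{-n-1}$ times
its oscillation on $B^-(\zeta,r)$. We may assume $u(z)>0$. Put
$r_i=2^{-i-2}\eps$ and $z_0=z$. As long as it is possible, choose
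$z_{i+1}\in B^-(z_i,r_i)$ with $u(z_{i+1})>2^nu(z_i)$. These points stay
in the compact set $B(z,\eps/2)$, so the process stops at some $i$.

Then $u(z_i)\geq2^{ni}u(z)$, and $0\leq u\leq2^nu(z_i)$ on
$B^-(z_i,r_i)$. Hence $u\geq u(z_i)/2$ on $B^-(z_i,\lambda r_i)$. By
\eqref{poly},
\[
u(z')\geq\tfrac12c_k(\lambda r_i)^n2^{ni}u(z)
=\tfrac12c_k(\lambda\eps/4)^nu(z).
\]
This is \eqref{H}.

\smallskip
Thus $P_A$ satisfies (H), and hence (HK) by Proposition \ref{prp1}. The
fundamental solution of $P_A^*$ is the transpose of that of $P_A$. By
\eqref{doubling}, we may replace $\BB(z,T)$ by $\BB(z',T)$ in
\eqref{upper} and \eqref{lower}. So $P_A^*$ satisfies (HK). After
reversing time, $P_A^*$ is again of the form \eqref{P}, and the first
part of the proof shows that it satisfies (H). \qed

\medskip
Iterating \eqref{osc} also gives a scale invariant H\"older estimate for
the solutions of $P_Au=0$. In particular, bounded solutions on $\X$ are
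constant.

\section{Harnack inequality on fixed balls and applications}\label{sect5}

\emph{Proof of Theorem \ref{th2}.} Let
\[
D\big((t,x),(t',x')\big)=|t-t'|+\Psi\big(d(x,x')\big).
\]
This is a quasi-distance satisfying (D1) and (D2). For any operator of
the form \eqref{P}, each of PHI$(\Psi)$ and (H) is equivalent to the
following property.
\begin{itemize}
\item[(C)] For every $k\geq1$ there is $C$ such that
$u(t,x)\leq Cu(t',x')$ whenever $\Psi(r)/k\leq t'-t\leq k\Psi(r)$, the
points $x,x'$ are joined by a path of length at most $kr$, and $u$ is a
solution near, and nonnegative on, the product of $[t-\Psi(r)/k,t']$ with
the closed $r/k$-neighbourhood of the path.
\end{itemize}
Indeed, (C) gives (H) if we take a geodesic and $\Psi(r)=T$. It gives
PHI$(\Psi)$ if we take $k=3$ and a path through the centre of the ball.

For the converse, divide the path and the interval $[t,t']$ into $j$
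equal parts. Let $T_j=(t'-t)/j$ and $\rho_j=\Psi^{-1}(T_j)$. With
constants depending on $k$,
\[
c\,j^{-1/\beta_1}r\leq\rho_j\leq Cj^{-1/\beta_2}r .
\]
As $j\to\infty$, the ratio $\rho_j/r$ tends to $0$. Since $\beta_1>1$,
the length of a step, which is at most $kr/j$, is $o(\rho_j)$. So for $j$
large in terms of $k$ and $\Psi$, each step is covered by one application
of (H) with parameter $2$. It is equally covered by one application of
PHI$(\Psi)$ with radius $\Psi^{-1}(2T_j/5)$, the endpoint of the step
lying on the top of the cylinder. This proves the equivalence.

It remains to check (D3). Fix $x_0$ and $r$, and let $T=\Psi(r)$. Define
\[
v(t,x)=\int_{B_d(x_0,r)}\Gamma\big((t,x),(0,y)\big)\,d\mu(y)
\quad\text{for }t>0,
\]
and $v=1$ for $t\leq0$. This is a solution for $P_0$ both in
$\RR\times B_d(x_0,r)$ and in $(0,\infty)\times M$. Using (C) in the first
set, we get $v(T,x_0)\geq c$. Using it in the second, we get
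$v(2T,\cdot)\geq c$ on $B_d(x_0,2r)$. Since
$\int v(2T,\cdot)\,d\mu\leq\mu(B_d(x_0,r))$, the measure $\mu$ is
doubling. Hence (D3) holds, and Theorem \ref{th1} applies. \qed

\begin{rmk}
Let $b$ be independent of $t$, and suppose that
$\partial_t+b\cdot\nabla-\dv\nabla$ satisfies PHI$(\Psi)$. Then so does
$\partial_t+\lambda b\cdot\nabla-\dv\nabla$ for every real $\lambda\neq0$.
For $\lambda>0$ take $A=\lambda^{-1}I$ and rescale time, which preserves
(C). For $\lambda<0$ pass to the adjoint.
\end{rmk}

As a first application, the Harnack inequality for one linear operator
implies it for a whole class of nonlinear equations.

\begin{prp}\label{prp3}
Under the hypothesis of Theorem \ref{th1} or \ref{th2}, the corresponding
Harnack inequality holds for the weak solutions of
\[
\partial_tu+b\cdot\nabla u=\dv\mathcal A(t,x,u,\nabla u),
\]
provided that $\mathcal A$ is a Carath\'eodory function with
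$\mathcal A(t,x,u,\xi)\cdot\xi\geq\Lambda^{-1}|\xi|^2$ and
$|\mathcal A(t,x,u,\xi)|\leq\Lambda|\xi|$.
\end{prp}

\begin{proof}
Where $\nabla u\neq0$, put $e=\nabla u/|\nabla u|$ and write
$\mathcal A/|\nabla u|=pe+p'$ with $p'\perp e$. Define
\[
A\xi=\xi+(p-1)(\xi\cdot e)e+(\xi\cdot e)p'-(\xi\cdot p')e .
\]
Elsewhere put $A=I$. Then $A$ is $3\Lambda$-elliptic and
$A\nabla u=\mathcal A$, so $P_Au=0$.
\end{proof}

The second application concerns operators which mix divergence and
nondivergence form.

\begin{prp}\label{prp4}
Let $a(x)$ be a smooth symmetric $\Lambda$-elliptic matrix on $\RR^n$,
and let $\omega>0$ solve $\sum\partial_i\partial_j(a_{ij}\omega)=0$. Let
$S(t,x)$ be a measurable matrix with $S\xi\cdot\xi\geq0$ and
$|S\xi|\leq\Lambda|\xi|$. Then the equation
\[
\partial_tu=\sum_{i,j}a_{ij}\,\partial_i\partial_ju
+\frac1\omega\sum_{i,j}\partial_i\big(\omega S_{ij}\,\partial_ju\big)
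\]
satisfies {\rm PHI}$(r^2)$ in Euclidean balls, with a constant depending
only on $n$ and $\Lambda$.
\end{prp}

\begin{proof}
Let $d\mu=\omega\,dx$ and
$b_j=\omega^{-1}\sum_i\partial_i(a_{ij}\omega)$. Then $\dv b=0$ and
$P_a=\partial_t-\sum a_{ij}\partial_i\partial_j$. By the theorem of
Krylov and Safonov \cite{KS}, this operator satisfies PHI$(r^2)$ with a
constant depending only on $n$ and $\Lambda$. Apply Theorem \ref{th2}
with $A_0=a$ and $A=a+S$.
\end{proof}

\begin{rmk}\label{couette}
Here is an explicit case of Theorem \ref{th1} in which the drift changes
the geometry. On $M=\RR^2$ take the Couette operator
$P_0=\partial_t+y\partial_x-\Delta$. For $z=(t,x,y)$ and $z'=(t',x',y')$,
put $T=t-t'$ and $\xi=x-x'-T(y+y')/2$. For $T>0$,
\[
\Gamma(z,z')=\frac{1}{4\pi\sqrt{T(T+T^3/12)}}
\exp\Big(-\frac{(y-y')^2}{4T}-\frac{\xi^2}{4(T+T^3/12)}\Big).
\]
Let $D(z,z')=|T|+(y-y')^2+\min(\xi^2,|\xi|^{2/3})$. This is a
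quasi-distance, because
\[
\xi(z,z'')-\xi(z,z')-\xi(z',z'')
=\tfrac12\big((t-t')(y'-y'')+(t'-t'')(y'-y)\big).
\]
Its balls have measure comparable to $T^2(1+T)$. Conditions (D1)--(D3)
and (HK) can be read from these formulas. Hence
$\partial_t+y\partial_x-\dv(A\nabla)$ satisfies (H) and (HK), uniformly
over all scales, for every measurable $\Lambda$-elliptic $A$. The heat
operator $\partial_t-\Delta$ does not satisfy (H) for this $D$, since its
kernel violates \eqref{upper} for large $T$.
\end{rmk}

\end{document}
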